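\documentclass[letterpaper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[boxed]{algorithm2e}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{defn}{Definition}[section]

\newcommand{\F}{\mathbb{F}}
\newcommand{\s}{\mathcal{F}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\goal}{\mathit{goal}}

\title{Strongly Explicit Non-Adaptive Group Testing Schemes\\ of Almost Optimal Size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In group testing, up to $r$ defective items out of $n$ have to be found by asking, for sets fixed in advance, whether they contain a defective. Porat and Rothschild construct a scheme of $O(r^2\ln n)$ tests in $\Theta(rn\ln n)$ time. We give a scheme of $r^{2+o(1)}\ln n$ tests which is \emph{strongly} explicit: whether an item takes part in a test is decided in $\poly(\ln n)$ time, with no preprocessing. Its size is optimal up to the factor $r^{o(1)}$, whereas earlier strongly explicit schemes lose a fixed power of $r$ or of $\ln n$. We also show that the size $O(r^2\ln n)$ can be kept if $o(n)$ preprocessing time is allowed. The main ingredient is a simple way to shrink the alphabet of a code. It also gives binary $\eps$-balanced codes which are closer to the Gilbert-Varshamov bound than those of Ta-Shma.
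\end{abstract}

\section{Introduction}

Group testing is the task of locating a few defective items in a large collection by examining subsets of it. A test of a subset is positive when the subset contains a defective. In the \emph{non-adaptive} version, all the subsets are chosen before any outcome is seen.

The subject began with Dorfman's proposal to pool blood samples \cite{Dorfman}. In many later uses, such as file retrieval \cite{KS} and data streams, the items are not physical objects but all the possible keys of some length. Then $n$ is exponential in the length of a key, and no algorithm can afford to go over the items. What it needs is to find quickly the tests to which one given key belongs. A scheme which allows this, in time polynomial in $\ln n$ per test, is called \emph{strongly explicit}.

Suppose at most $r\ge2$ of the $n$ items are defective. Every non-adaptive scheme (an $(n,r)$-GT) has $\Omega(\min[r^2\log_r n,n])$ tests \cite{DR,Furedi}. Porat and Rothschild \cite{PR} construct one with $O(\min[r^2\ln n,n])$ tests deterministically. Their algorithm keeps a counter for every item, and takes $\Theta(rn\ln n)$ time even when only a short description of the scheme is wanted. In this paper we reduce the time to $\poly(\ln n)$ per test, while the number of tests grows by a factor of $r^{o(1)}$ which does not depend on $n$.

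\subsection{Error Correction Codes}The schemes of \cite{KS,PR} come from codes. A code of length $m$ over $q$ letters, in which two codewords agree in at most $m/r$ positions, gives a scheme of $mq$ tests. For messages of $k$ bits, the Gilbert-Varshamov (GV) bound promises such a code with $q=O(r)$ and $m=O(rk)$.

Algebraic codes achieve the right length, but with too large an alphabet. Reed-Solomon codes need about $rk$ letters, and algebraic geometric codes need about $r^2$. Concatenation reduces the alphabet to $O(r)$, but multiplies the length by about $r$. We show how to reduce the alphabet almost to $r$ while hardly changing the length.

\subsection{Previous Results}

Kautz and Singleton \cite{KS} used Reed-Solomon codes to get strongly explicit schemes of size $O(r^2\log^2_{r\ln n}n)$. The same reduction gives size $O(r^3\log_r n)$ from asymptotically good algebraic geometric codes. When $r$ is at least about $\sqrt{\ln n}$, it gives size $O((r^2\log_r n)^{5/4})$ from the Hermitian codes of Ben-Aroya and Ta-Shma \cite{BT}. See \cite{Cheraghchi} for these instantiations. To our knowledge these are the best strongly explicit bounds. When $r$ is about $\ln n$ they give, up to factors of $\ln\ln n$, schemes of $\ln^4n$, $\ln^4n$ and $\ln^{3.75}n$ tests, while $\ln^3n$ tests suffice.

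Other work has gone in different directions. Indyk, Ngo and Rudra \cite{INR} found schemes of size $O(r^2\ln n)$ with fast decoding, by a probabilistic argument. The Kautz-Singleton scheme has been analyzed further for random sets of defectives \cite{TS}. The range in which no scheme is smaller than individual testing was recently determined asymptotically \cite{HL}.

Regarding codes, Porat and Rothschild meet the GV bound in time linear in the size of the list of all codewords. Yuan and Zhu \cite{YZ} do so in time $2^{O(m/\sqrt{\log m})}$ for binary codes of fixed rate. In polynomial time, the closest approach at low rates is due to Ta-Shma \cite{TaShma}; see also \cite{HMZ}. His binary codes have relative distance $(1-\eps)/2$ and length $k/\eps^{2+\beta}$, where
\[
\beta=O\left(\left(\frac{\ln\ln(1/\eps)}{\ln(1/\eps)}\right)^{1/3}\right).
\]
This does not yield small testing schemes. The direct route needs bias about $1/r$ over an alphabet of size about $r$, and results in at least $r^3\ln n$ tests.

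\subsection{Our Results}

For $r\ge3$ write
\[
\Lambda(r)=e^{\sqrt{\ln r\,\ln\ln r}}=r^{o(1)}.
\]
Every $o(1)$ in an exponent tends to zero as $r\to\infty$ (or $\eps\to0$), uniformly in $n$ and $k$. Our main result is the first strongly explicit scheme whose size is within $r^{o(1)}$ of the lower bound for all $n$ and $r$.

\begin{thm}\label{res:main}
For all $3\le r<n$ there is a strongly explicit $(n,r)$-GT with at most
\[
\min\left[\,r^2\,\Lambda(r)^{2+o(1)}\ln n,\; n\,\right]
\]
tests.
\end{thm}

When $r$ is about $\ln n$, this is $(\ln n)^{3+o(1)}$ tests. The codes behind Theorem~\ref{res:main} also improve the exponent $1/3$ in Ta-Shma's bound to $1/2$.

\begin{thm}\label{res:binary}
For all $k\ge1$ and $0<\eps\le1/3$ there is a strongly explicit binary linear code of dimension $k$ and length at most $k\eps^{-2}\Lambda(1/\eps)^{2+o(1)}$, in which every nonzero codeword has relative weight between $(1-\eps)/2$ and $1/2$.
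\end{thm}

The natural goal is Theorem~\ref{res:main} without the factor $\Lambda(r)^{2+o(1)}$, and we do not reach it. If the size of \cite{PR} is to be kept, we prove a much smaller saving in time, which still brings it below the number of items.

\begin{thm}\label{res:exact}
For all $1\le r<n$, a description of an $(n,r)$-GT with $O(\min[r^2\ln n,n])$ tests can be computed deterministically in $O(ne^{-\sqrt{\ln n}})$ time. Given the description, membership of an item in a test is decided in $\poly(\ln n)$ time.
\end{thm}

\subsection{The Paper Outline}

Section~\ref{sec:def} fixes the definitions, and Section~\ref{sec:back} recalls how a code is turned into a scheme. Section~\ref{sec:main} derives Theorems~\ref{res:main} and~\ref{res:exact} from two constructions of codes. The first construction, which is the heart of the paper, is given in Section~\ref{sec:code} together with the proof of Theorem~\ref{res:binary}. The second is given in Section~\ref{sec:lazy}.

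\section{Problem Definitions}\label{sec:def}

\begin{defn}
A family $\s$ of subsets (tests) of $[n]$ is an \emph{$(n,r)$-GT} if, whenever $A\subseteq[n]$ has at most $r$ elements and $x\in[n]\setminus A$, some test contains $x$ and misses $A$. The schemes of a construction are \emph{strongly explicit} if a deterministic algorithm, given $n$, $r$, an item and the index of a test, decides in $\poly(\ln n)$ time whether the item is in the test.
\end{defn}

It is convenient to measure a code by its number of zeros rather than by its distance, and to require linearity only over $\F_2$.

\begin{defn}
An \emph{$\langle m,k,z\rangle_b$-code} is an $\F_2$-linear map $\C:\F_2^k\to(\F_2^b)^m$ such that for every $x\ne0$, at most $z$ of the letters $\C(x)[1],\dots,\C(x)[m]$ are zero. It is \emph{strongly explicit} if, given the parameters and a position $i$, the $b\times k$ matrix of $x\mapsto\C(x)[i]$ can be computed deterministically in $\poly(k,b,\log m)$ time.
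\end{defn}

By linearity, the codewords of two distinct messages agree in at most $z$ positions. Deleting positions does not increase $z$. We identify $\F_{2^b}$ with $\F_2^b$ through a polynomial basis, which can be found deterministically in $\poly(b)$ time \cite{Shoup}. In particular, a linear code of dimension $k$ over $\F_{2^b}$ is a code in our sense, with messages of $kb$ bits.

\section{Background}\label{sec:back}

As in \cite{PR}, we phrase the constructions in terms of strongly-selective families.

\begin{defn}
A family $\s$ of subsets of $[n]$ is an \emph{$(n,r)$-SSF} if for every $A\subseteq[n]$ with $|A|\le r$ and every $x\in A$, there is $T\in\s$ with $T\cap A=\{x\}$.
\end{defn}

An $(n,r+1)$-SSF is an $(n,r)$-GT, as one sees by applying the definition to $A\cup\{x\}$. The $n$ singletons form an $(n,r)$-SSF for every $r$.

\subsection{Reducing Codes to SSFs}

The following reduction is due to Kautz and Singleton \cite{KS}. Let $\C$ be an $\langle m,k,z\rangle_b$-code and let $n\le2^k$. Identify the item $j\in[n]$ with the binary expansion of $j-1$, a vector of $\F_2^k$. The family $\s(\C)$ has one test for each position $i\in[m]$ and each letter $v\in\F_2^b$, namely
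\[
T_{i,v}=\{x\in[n] : \C(x)[i]=v\}.
\]
Deciding membership in a test amounts to computing one letter of one codeword.

\begin{lem}\label{lem:KS}
If $z\le m/r$, then $\s(\C)$ is an $(n,r)$-SSF of size at most $m2^b$.
\end{lem}

\begin{proof}
Let $x\in A$ and $|A|\le r$. The codewords of the other members of $A$ agree with $\C(x)$ in at most $(r-1)z<m$ positions altogether. If $i$ is any remaining position and $v=\C(x)[i]$, then $T_{i,v}\cap A=\{x\}$.
\end{proof}

\section{Main Theorem}\label{sec:main}

We first prove a form of Theorem~\ref{res:main} with a free parameter and explicit constants.

\begin{thm}\label{thm:ssf}
For all integers $2\le r\le n$ and $\ell\ge1$ there is an $(n,r)$-SSF of size at most
\[
(4\ell)^{2\ell+1}\,(8r)^{2+1/\ell}\,\lceil\log_2n\rceil,
\]
in which membership is decided deterministically in $\poly(\ell,\ln n)$ time.
\end{thm}

\begin{proof}
Let $k=\lceil\log_2n\rceil$. Theorem~\ref{thm:code} below gives a strongly explicit $\langle m,k,m/r\rangle_d$-code for which $m2^d$ is at most the stated size. Apply Lemma~\ref{lem:KS}. The bound on the time holds because $k$, $d$ and $\log m$ are all polynomial in $\ell$ and $\ln n$.
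\end{proof}

\begin{proof}[Proof of Theorem~\ref{res:main}]
Take $\ell=\lceil\sqrt{\ln r/\ln\ln r}\,\rceil$. Then $\ln(4\ell)=(\frac12+o(1))\ln\ln r$, and so
\begin{equation}\label{eq:ell}
(4\ell)^{2\ell+1}=\Lambda(r)^{1+o(1)},\qquad (8r)^{1/\ell}=\Lambda(r)^{1+o(1)}.
\end{equation}
The same holds for $(8(r+1))^{1/\ell}$. Use Theorem~\ref{thm:ssf} with $r+1$ in place of $r$, or the singletons if they are fewer.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{res:exact}]
It suffices to describe an $(n,r)$-SSF of size $O(r^2\ln n)$ for $2\le r\le n$, and we may assume that $n$ exceeds any given constant. Put $\lambda=\sqrt{\ln n}$.

If $\ln r\ge\lambda$, we use the scheme of \cite{KS}, which needs no preprocessing. Let $k=\lceil\log_rn\rceil\le2\lambda$, and let $q$ be the least power of two with $q\ge rk$. The Reed-Solomon code of dimension $k$ and length $q$ over $\F_q$ has at least $n$ codewords, and each nonzero one has fewer than $k\le q/r$ zeros. Lemma~\ref{lem:KS} gives $q^2\le16r^2\ln n$ tests.

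Suppose $\ln r<\lambda$. We use Theorem~\ref{thm:lazy} below, whose running time is $O((11r)^k(qk)^c)$ for an absolute constant $c\ge1$. Let $A=\lceil11e^{6c+6}\rceil$, let $q$ be the least power of two with $q\ge Ar$, and let $k=\lceil\log_qn\rceil$. The resulting SSF has $16rkq\log_2q=O(r^2\ln n)$ tests, and the generator matrix is its description. For large $n$ we have $q\le e^{2\lambda}$, and hence $\lambda/2\le k\le e^{\lambda}$. Since $q^k\le qn$,
\[
(11r)^k(qk)^c\le(11/A)^k\,qn\,(qk)^c\le e^{-(3c+3)\lambda}\,e^{(3c+2)\lambda}\,n=ne^{-\lambda}.\qedhere
\]
\end{proof}

\section{Approaching the Gilbert-Varshamov Bound Strongly Explicitly}\label{sec:code}

We start from a code of the right length whose letters are about twice too long. A standard way to shorten a letter is to read it as a polynomial and evaluate it at a point. The point becomes part of the position, so the length is multiplied by the size of the field. This is concatenation with a Reed-Solomon code, or equivalently composition of universal hash families \cite{BJKS,Stinson}.

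We instead produce the short letter in $\ell$ small pieces, each an evaluation over a small field. The new idea is that \emph{all the evaluation points chosen so far are used again, to select the long letter from which the next piece is made}. This reuse is harmless for a simple reason. The long code has few zeros in total, so it has few zeros on any set of positions, even a set that depends on the message. Recycling of random choices is also central to \cite{TaShma}, where it is done by walks on expanders and analyzed spectrally. Here we only count roots.

Subsection~\ref{sec:long} provides the codes with long letters, Subsection~\ref{sec:short} shortens the letters, and Subsection~\ref{sec:param} sets the parameters.

\subsection{Codes with Long Letters}\label{sec:long}

We rely on the following known properties of the Garcia-Stichtenoth tower. Items 1 and 2 are from \cite{GS}, and item 3 is from \cite{Shum}.

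\begin{thm}[\cite{GS,Shum}]\label{thm:GS}
Let $s\ge8$ be a power of two and let $h\ge2$. Let $F=\F_{s^2}(x_1,\dots,x_h)$ be the function field defined by
\[
x_{i+1}^s+x_{i+1}=\frac{x_i^s}{x_i^{s-1}+1}\qquad(1\le i<h).
\]
\begin{enumerate}
\item Each of these equations defines an extension of degree $s$. The genus of $F$ is less than $s^h$. The function $x_1$ has a single pole $P_\infty$ in $F$, and this pole has degree one.
\item The set $X$ of solutions $(\alpha_1,\dots,\alpha_h)\in(\F_{s^2}\setminus\F_s)^h$ of the equations has $(s-1)s^h$ elements. They correspond to distinct places of degree one, other than $P_\infty$.
\item For $D<|X|$, a generator matrix of the code obtained by evaluating the Riemann-Roch space $L(DP_\infty)$ on $X$ can be computed deterministically in $\poly(|X|)$ time.
\end{enumerate}
\end{thm}

Consecutive codes in the tower differ in length by a factor of $s$, which is more than we can afford. We fill the gaps by passing to intermediate fields, a known device (see \cite{Ballet}). In characteristic two this takes only linear algebra.

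\begin{lem}\label{lem:long}
For all $k\ge1$ and $d\ge3$ there is a strongly explicit $\langle k2^d,k,8k\rangle_{2d}$-code.
\end{lem}

\begin{proof}
Let $s=2^d$. If $k\le s$, take the bits of $x$ as the coefficients of a polynomial of degree less than $k$, and evaluate it at the first $ks$ elements of $\F_{s^2}$. A nonzero message gives fewer than $k$ zeros.

Suppose $k>s$. Let $K$ be the power of two with $2k\le K<4k$, and let $h$ satisfy $s^{h-1}<K\le s^h$, so that $h\ge2$. Let $W\subseteq\F_{s^2}^X$ be the code of Theorem~\ref{thm:GS} with $D=2s^h<|X|$. A nonzero function in $L(DP_\infty)$ has at most $2s^h$ zeros. Thus evaluation on $X$ is injective, and $\dim W\ge s^h$ by the Riemann-Roch theorem.

For $c\in\F_s$ we have $c^s+c=0$. Therefore $x_h\mapsto x_h+c$ defines an automorphism of $F$ which fixes $x_1,\dots,x_{h-1}$, and hence fixes $P_\infty$. It follows that $W$ is preserved by the permutation $\tau_c$ of $X$ which adds $c$ to $\alpha_h$. Choose an additive subgroup $H\subseteq\F_s$ of order $s^h/K<s$. Its orbits on $X$ all have size $|H|$. Let $W^H$ be the space of words of $W$ which are constant on each orbit.

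We claim that $\dim W^H\ge\dim W/|H|$. On any space preserved by $\tau_c$, the linear map $\tau_c+1$ has square zero. Its image is then contained in its kernel, so the words fixed by $\tau_c$ form a subspace of at least half the dimension. The maps $\tau_c$ commute, so we may apply this to the members of a basis of $H$ one after another. This proves the claim, and gives $\dim W^H\ge K\ge k$.

Keep one position from each orbit. There are $(s-1)K\ge ks$ orbits, and a nonzero word of $W^H$ vanishes on at most $2s^h/|H|=2K<8k$ of them. Map the unit vectors of $\F_2^k$ to $k$ independent words of $W^H$, and retain $ks$ of the positions. Finally, $|X|<s^2K<4k^3$, so the whole generator matrix is found in $\poly(k)$ time.
\end{proof}

\subsection{Shortening the Letters}\label{sec:short}

Let $p$ be a power of two and $\ell$ a positive integer, such that $d=\ell\log_2p$ is at least $3$. Let $\B$ be the code of Lemma~\ref{lem:long} for $k$ and $d$. It has $kp^\ell$ positions. Each of its letters has $2d$ bits, which we read as the $2\ell$ coefficients of a polynomial over $\F_p$ of degree at most $2\ell-1$.

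Consider a forest with $kp$ roots and depth $\ell$, whose nodes at depth $i$ are
\[
V_i=[kp]\times\F_p^{\,i}.
\]
The children of $\nu\in V_i$ are the nodes $(\nu,a)$ with $a\in\F_p$. For $i<\ell$ we have $|V_i|=kp^{i+1}\le kp^\ell$. We can therefore assign distinct positions of $\B$ to the nodes of $V_i$, in lexicographic order. Nodes at different depths may share a position.

\begin{defn}
For a message $x$ and a node $\nu$ of depth less than $\ell$, let $f_{x,\nu}$ be the polynomial given by the letter of $\B(x)$ at the position assigned to $\nu$.
\end{defn}

The positions of the new code $\C$ are the leaves of the forest. Its letters lie in $\F_p^\ell\cong\F_2^d$, and are computed by Algorithm~\ref{alg:letter}.

\medskip
\begin{algorithm}[H]
\caption{Computing a letter of $\C$}\label{alg:letter}
\KwIn{a message $x\in\F_2^k$ and a leaf $(u,a_1,\dots,a_\ell)\in V_\ell$}
$\nu\leftarrow u$\;
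\For{$i=1,\dots,\ell$}{
 $y_i\leftarrow f_{x,\nu}(a_i)$\;
 $\nu\leftarrow(\nu,a_i)$\;
}
\KwOut{$(y_1,\dots,y_\ell)$}
\end{algorithm}
\medskip

\begin{lem}\label{lem:short}
$\C$ is a strongly explicit $\langle kp^{\ell+1},\,k,\,8kp(2\ell)^\ell\rangle_d$-code.
\end{lem}

\begin{proof}
Fix a leaf. The nodes visited by the algorithm do not depend on $x$, so each $y_i$ is an $\F_2$-linear function of $x$. Its matrix is computed in $\poly(k,d)$ time from the matrix of one letter of $\B$. It remains to count zeros.

Fix $x\ne0$. Call every root \emph{live}, and call a child $(\nu,a)$ live if $\nu$ is live and $f_{x,\nu}(a)=0$. The letter of $\C(x)$ at a leaf is zero exactly when the leaf is live. Let $Z_i$ be the number of live nodes in $V_i$, so that $Z_0=kp$.

Let $i<\ell$. A live node $\nu\in V_i$ with $f_{x,\nu}\ne0$ has at most $2\ell-1$ live children, since each of them is a root of $f_{x,\nu}$. A live node with $f_{x,\nu}=0$ has $p$ live children. But the nodes of $V_i$ occupy distinct positions of $\B$, so at most $8k$ of them have $f_{x,\nu}=0$. Hence
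\[
Z_{i+1}\le(2\ell-1)Z_i+8kp.
\]
By induction, $Z_i\le8kp(2\ell)^i$ for all $i\le\ell$.
\end{proof}

For illustration, let $\ell=2$. The letter at position $(u,a_1,a_2)$ is
\[
\bigl(f_{x,u}(a_1),\ f_{x,(u,a_1)}(a_2)\bigr).
\]
There are $p^2$ possible letters and $kp^3$ positions, and $O(kp)$ of the positions hold a zero. With $r=\Theta(p^2)$ we get $kp^5=O(r^{2.5}\ln n)$ tests. For large $r$ this already improves on the bound $O(r^3\log_rn)$.

\subsection{Choosing the Parameters}\label{sec:param}

A deeper forest allows a smaller field, at the price of a factor $2\ell$ in the number of zeros at each level.

\begin{thm}\label{thm:code}
For all integers $k,\ell\ge1$ and $r\ge2$ there is a strongly explicit $\langle m,k,m/r\rangle_d$-code with
\[
2^d\le8r(4\ell)^\ell,\qquad m\le k(4\ell)^{\ell+1}(8r)^{1+1/\ell}.
\]
In particular, $m2^d\le k(4\ell)^{2\ell+1}(8r)^{2+1/\ell}$.
\end{thm}

\begin{proof}
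Let $p$ be the power of two with $2\ell(8r)^{1/\ell}\le p<4\ell(8r)^{1/\ell}$. Then $2^d=p^\ell\ge8$, and Lemma~\ref{lem:short} applies. The fraction of zeros in a nonzero codeword is at most
\[
\frac{8kp(2\ell)^\ell}{kp^{\ell+1}}=8\left(\frac{2\ell}{p}\right)^{\ell}\le\frac1r.
\]
The upper bound on $p$ gives the stated bounds on $2^d=p^\ell$ and $m=kp^{\ell+1}$.
\end{proof}

The binary codes follow by the usual concatenation with the Hadamard code, as in \cite{AGHP,BT}.

\begin{proof}[Proof of Theorem~\ref{res:binary}]
Let $r=\lceil1/\eps\rceil$, and take the code of Theorem~\ref{thm:code} with $\ell$ as in \eqref{eq:ell}. Replace each letter $y\in\F_2^d$ by its $2^d$ inner products with the vectors of $\F_2^d$. Exactly half of these are $1$ if $y\ne0$, and none is if $y=0$. A codeword with $z$ zero letters thus gets relative weight $(1-z/m)/2$, and $0\le z/m\le\eps$ for every nonzero message. The new length is $m2^d\le k\eps^{-2}\Lambda(1/\eps)^{2+o(1)}$.
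\end{proof}

\section{Derandomizing Without Visiting Every Codeword}\label{sec:lazy}

We turn to the codes used for Theorem~\ref{res:exact}. Like Porat and Rothschild \cite{PR}, we choose the generator matrix by the method of conditional expectations. The difference is that our goal function ignores a codeword until it has used up half of its allowance of zeros. Such codewords are rare. They can be listed by guessing $k$ of their zeros and solving a linear system, as in Prange's information set decoding \cite{Prange}. A second term in the goal function keeps this list short.

\begin{thm}\label{thm:lazy}
Let $k\ge1$ and $r\ge2$ be integers, let $q=2^d\ge16r$, and let $m=16rkd$. In $(11r)^k\poly(q,k)$ time one can deterministically find rows $g_1,\dots,g_m\in\F_q^k$ such that every nonzero $x\in\F_q^k$ is orthogonal to at most $m/r$ of them.
\end{thm}

\subsection{The Goal Function}

We draw the rows from a small multiset, built as in \cite{AGHP}.

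\begin{lem}\label{lem:gamma}
In $\poly(q,k)$ time one can construct a multiset $\Gamma\subseteq\F_q^k$ such that $\Pr_{g\in\Gamma}[g\cdot x=0]\le2/q$ for every $x\ne0$.
\end{lem}

\begin{proof}
Let $E$ be the smallest extension of $\F_q$ with at least $kq$ elements, so that $|E|<kq^2$. Let $\mathrm{Tr}:E\to\F_q$ be the trace. For each $(\alpha,\beta)\in E^2$ put the row $g=(\mathrm{Tr}(\beta\alpha^{j-1}))_{j=1}^k$ in $\Gamma$. Then $g\cdot x=\mathrm{Tr}(\beta\sum_jx_j\alpha^{j-1})$. The inner sum vanishes for at most a $1/q$ fraction of the $\alpha$. For any other $\alpha$, the trace is uniform in $\F_q$ when $\beta$ is uniform in $E$.
\end{proof}

Split $[m]$ into $8d$ groups of $2rk$ positions. Let $\I$ be the family of all $k$-subsets of $[m]$ which lie inside one group, so that $|\I|\le8d(2er)^k$. Put $z_0=8kd$. Every set of at least $z_0$ positions contains a member of $\I$, by the pigeonhole principle.

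Suppose $g_1,\dots,g_i$ have been chosen. Let $Z_i(x)$ be the number of these rows which are orthogonal to $x$. For $I\in\I$, let $N_i(I)$ be the number of nonzero $x$ with $g_j\cdot x=0$ for all $j\in I\cap[i]$. Define
\[
\Phi_i=\Bigl(1+\frac2q\Bigr)^{m-i}\sum_{x\ne0}2^{\max[Z_i(x)-z_0,\,0]},\qquad
\Psi_i=\sum_{I\in\I}\Bigl(\frac2q\Bigr)^{|I\setminus[i]|}N_i(I),
\]
and let $\goal_i=\Phi_i/\Phi_0+\Psi_i/\Psi_0$. The algorithm takes each $g_i$ in turn to be a member of $\Gamma$ which minimizes $\goal_i$.

\begin{lem}\label{lem:goal}
$\goal_i\le2$ for all $0\le i\le m$.
\end{lem}

\begin{proof}
We have $\goal_0=2$. Fix $g_1,\dots,g_{i-1}$ and draw $g_i$ uniformly from $\Gamma$. The summand of $x$ in $\Phi$ changes only if $g_i\cdot x=0$, and then it at most doubles. By Lemma~\ref{lem:gamma} its expectation grows by a factor of at most $1+2/q$. Hence $\mathbb E\,\Phi_i\le\Phi_{i-1}$.

In $\Psi$, a term with $i\notin I$ is unchanged. If $i\in I$, the coefficient of the term is multiplied by $q/2$, while $\mathbb E\,N_i(I)\le(2/q)N_{i-1}(I)$. Hence $\mathbb E\,\Psi_i\le\Psi_{i-1}$, and the best choice of $g_i$ has $\goal_i\le\goal_{i-1}$.
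\end{proof}

\subsection{Evaluating the Goal Function}

\begin{proof}[Proof of Theorem~\ref{thm:lazy}]
We first check the output. Since $2m/q\le2kd$, Lemma~\ref{lem:goal} gives, for every $x\ne0$,
\[
2^{Z_m(x)-z_0}\le\Phi_m\le2\Phi_0\le2e^{2kd}q^k\le2^{5kd}.
\]
Thus $Z_m(x)\le13kd<m/r$.

For the running time, consider step $i$ and a candidate row $g_i$. Each $N_i(I)$ equals $q^{k-\rho}-1$, where $\rho$ is the rank of the rows indexed by $I\cap[i]$. So $\Psi_i$ is computed in $|\I|\poly(q,k)$ time.

To compute $\Phi_i$, note that the summand of $x$ is $1$ unless $Z_{i-1}(x)\ge z_0$. In that case $x$ is orthogonal to all the rows indexed by some $I\in\I$ with $I\subseteq[i-1]$. List the nonzero solutions of the linear system of every such $I$. These sets $I$ have coefficient $1$ in $\Psi_{i-1}$, so the length of the list is at most
\[
\Psi_{i-1}\le2\Psi_0\le2\cdot2^k|\I|\le16d(11r)^k.
\]
Remove repetitions by sorting, and compute the summands of the listed vectors directly. Each of the other nonzero vectors contributes $1$, and their number is known.

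All the quantities are rational numbers of $\poly(q,k)$ bits, so they are computed exactly. There are $m|\Gamma|=\poly(q,k)$ evaluations in total.
\end{proof}

\section{Conclusion and Open Problems}

We have given strongly explicit group testing schemes with $r^{2+o(1)}\ln n$ tests. Thus the exponent of $r$ and the exponent of $\ln n$ can both be optimal, without ever going over the items. The codes behind the schemes need only Reed-Solomon and Garcia-Stichtenoth codes, and a count of roots along a forest.

It remains open whether a strongly explicit scheme can have $O(r^2\ln n)$ tests for all $n$ and $r$. Theorem~\ref{res:main} misses this by the factor $\Lambda(r)^{2+o(1)}$, and Theorem~\ref{res:exact} by its preprocessing. A solution through codes of the kind used here, with $m2^d=O(r^2k)$, would give $\eps$-balanced codes of length $O(k/\eps^2)$ by the proof of Theorem~\ref{res:binary}. That is itself a well known open problem. An intermediate step would be to replace $\Lambda(r)$ by a power of $\ln r$. Our results also leave unchanged the factor $\ln r$ between the smallest known schemes and the lower bound. Finally, it would be interesting to know whether the same reuse of evaluation points gives selectors of almost optimal size with linear dependence on $\ln n$, a step towards a question raised in \cite{PR}.

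\end{document}
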